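# The Approximation Curve of Every Cardinality-Constrained Boolean CSP

Claude

*Autonomous unpublished manuscript*

## Abstract

In a $\mu$-constrained instance of Max-CSP$(\psi)$, exactly a $\mu$ fraction of the variables must be set to $1$. Assuming the Small-Set Expansion Hypothesis (SSEH), we determine the optimal approximation ratio of this problem for every Boolean predicate $\psi$, up to a factor depending only on the arity. For $\mu\le 1/2$ the ratio is
$$\Theta\big(\mu^{A}\log^{B}(1/\mu)\big),$$
where the rational number $A\ge 0$ and the bit $B$ are read off from an explicit piecewise linear function of one variable. The ratio is attained by rounding a basic semidefinite program.

For Densest-$k$-SubHypergraph of arity $r$ we also find the leading constant: the optimal ratio is $(\mathrm e\,r(r-1)+o(1))\,\mu^{r-1}\ln(1/\mu)$ as $\mu\to0$. For CSPs over any finite domain with any prescribed label frequencies, we determine the ratio up to one logarithmic factor.

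The hardness results come from one reduction, whose variables are Poisson point configurations on a Small-Set Expansion instance. It uses neither long codes nor the invariance principle.

## 1 Introduction

Raghavendra's theorem [Rag08] identifies the approximation threshold of every Max-CSP with the integrality gap of a semidefinite program, assuming the Unique Games Conjecture. Much less is known once the number of variables receiving each label is prescribed. This setting includes Densest-$k$-Subgraph, Max-Bisection and Max-$k$-Coverage. The threshold now depends on the prescribed fraction $\mu$, and it may tend to zero with $\mu$.

Ghoshal and Lee [GL23] studied this *approximation curve* for general Boolean predicates. They showed that a Lasserre integrality gap yields SSEH-hardness, losing a factor of $\log^2(1/\mu)$ and a factor depending on the arity. Their theorem comes with no matching algorithm, and it does not say what the gap of a given predicate is. Even for their example $\psi^{-1}(1)=\{100,011\}$, which they approximate within $\mu^{3/4}$, the correct power of $\mu$ was left undetermined. Two questions remain.

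**Question 1.** *What is the approximation curve of a given predicate?*

**Question 2.** *Which relaxation attains it? Are higher levels of the Lasserre hierarchy needed?*

We answer both, up to constant factors, for all Boolean predicates.

### 1.1 Our Results

Let $\Sigma$ be a finite domain, let $r\ge2$, and let $\psi:\Sigma^r\to\{0,1\}$ be a predicate that is not identically zero. An instance consists of $n$ variables and a probability distribution on ordered $r$-tuples of distinct variables, called edges. Given positive frequencies $\nu=(\nu_\sigma)_{\sigma\in\Sigma}$, a labeling is *feasible* if it uses each label $\sigma$ exactly $\nu_\sigma n$ times. Its *value* is the probability that a random edge satisfies $\psi$. We write $\mathsf{Opt}$ for the best value of a feasible labeling. An algorithm has ratio $\alpha\le1$ if it outputs a feasible labeling of expected value at least $\alpha\cdot\mathsf{Opt}$. Hardness statements are asserted only when the stated ratio is below $1$.

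In the Boolean case $\nu=(1-\mu,\mu)$. By exchanging the labels we may assume $\mu\le1/2$. We put $L=\ln(1/\mu)$ and identify a string with its support.

**Definition 1.1 (Exponents of a predicate).** For accepted strings $a,b$ and $\tau\ge0$, let
$$\Phi_{a,b}(\tau)=\min(\tau,1)\,|a\cap b|+|b\setminus a|-\tau,\qquad \Phi_a(\tau)=\min_{b\in\psi^{-1}(1)}\Phi_{a,b}(\tau).$$
Let $A$ be the maximum of $\Phi_a(\tau)$ over accepted $a$ and $\tau\ge0$. Let $B=1$ if $A>0$ and the maximum is attained at only finitely many pairs $(a,\tau)$. Otherwise let $B=0$.

Each $\Phi_a$ is concave and piecewise linear with integer slopes. It vanishes at $0$ and has slope $-1$ on $[1,\infty)$. Hence $A$ is a nonnegative rational number, and it is attained only at points $\tau\le1$.

**Theorem 1.2 (Boolean predicates).** For every $r$ there are $C_1,C_2>0$ such that the following holds for every $\psi:\{0,1\}^r\to\{0,1\}$ that is not identically zero.

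1. A randomized polynomial-time algorithm has ratio $C_1\mu^AL^B$ on all instances with $2r\le\mu n\le n/2$. The running time does not depend on $\mu$.
2. Assuming SSEH, for every rational $\mu\in(0,1/2]$ it is NP-hard to approximate $\mathsf{Opt}$ within $C_2\mu^AL^B$.

The algorithm uses a linear program when $B=0$ and a basic semidefinite program when $B=1$. So, under SSEH and $\mathsf{NP}\not\subseteq\mathsf{BPP}$, no constant number of Lasserre rounds improves on these relaxations by more than a constant factor. The following examples are computed in Appendix A.

| Accepted strings | Optimal ratio |
|---|---|
| each contains an accepted string of weight at most $1$ | $\Theta(1)$ |
| $100,\ 011$ | $\Theta(\sqrt\mu\,L)$ |
| two disjoint strings of weights $1\le w\le s$, with $s\ge2$ | $\Theta(\mu^{w-w/s}L)$ |
| $1110,\ 1001$ | $\Theta(\mu)$ |
| a symmetric set with least weight $w\ge2$ | $\Theta(\mu^{w-1}L)$ |

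For the AND predicate, which is Densest-$k$-SubHypergraph with $k=\mu n$, the two bounds agree asymptotically.

**Theorem 1.3 (Sharp threshold for AND).** Fix $r\ge2$. For each fixed rational $\mu$, there is a randomized polynomial-time algorithm for $\mu$-constrained Max-CSP$(\mathrm{AND}_r)$ with ratio
$$(1-o(1))\,\mathrm e\,r(r-1)\,\mu^{r-1}L .$$
Assuming SSEH, it is NP-hard to achieve $(1+o(1))\,\mathrm e\,r(r-1)\,\mu^{r-1}L$. Here $o(1)\to0$ as $\mu\to0$. In particular, the threshold for Densest-$k$-Subgraph is $(2\mathrm e+o(1))\,\mu\ln(1/\mu)$.

For an arbitrary domain, define
$$\Lambda(\psi,\nu)=\min_{a\in\psi^{-1}(1)}\ \min_{0<c\le1}\ \max_{b\in\psi^{-1}(1)}\ \frac1c\prod_{i=1}^r\min\Big\{1,\ \nu_{b_i}\max\Big(1,\frac{c}{\nu_{a_i}}\Big)\Big\},$$
and let $L_\nu=1+\lceil\ln(1/\min_\sigma\nu_\sigma)\rceil$.

**Theorem 1.4 (All finite domains).** A randomized polynomial-time algorithm has ratio $\Omega(\Lambda(\psi,\nu))$ whenever $\nu_\sigma n\ge2r$ for all $\sigma$. Assuming SSEH, for every rational $\nu$ it is NP-hard to achieve ratio $O(\Lambda(\psi,\nu)L_\nu)$. The hidden constants depend only on $r$ and $|\Sigma|$.

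**Remark 1.5 (What is not proved).** The algorithms are unconditional, but all hardness results assume SSEH, which we neither prove nor refute. Outside Theorem 1.3 we do not determine leading constants. In particular, we do not determine the exact threshold of Max-Bisection.

### 1.2 Related Work

**Globally constrained CSPs.** Raghavendra and Tan [RT12] gave a general Lasserre rounding framework. Austrin and Stanković [AS19] obtained tight Unique Games hardness for several binary predicates. Brakensiek, Huang, Potechin and Zwick [BHPZ25] gave evidence that Max-Bisection is harder than Max-Cut. Recent preprints announce proofs of the Unique Games Conjecture and of constant-factor hardness for Uniform Sparsest Cut [OAI26a, OAI26b]. Neither is known to imply SSEH, and we use neither.

**Biased CSPs.** The closest result is the classification of Ghoshal and Lee [GL22] for a different model. There the weight of a labeling is *at most* $\mu$, and variables may be so heavy that they are forced to $0$. The curve is then governed by the heaviest minimal accepted string, and its exponent is an integer. As [GL23] observes, that classification does not carry over to the model studied here. For AND, [GL22] gives an algorithm with ratio $\Omega(\mu^{r-1}L)$ running in time $n^{\mathrm{poly}(1/\mu)}$, and hardness at $O(r^3\mu^{r-1}L)$. Theorem 1.3 closes this gap.

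**Techniques.** Gaining a logarithm over independent rounding by Gaussian projections is familiar from large-alphabet CSPs [KKT15, MNT16]. Tests with inverse-logarithmic correlation appear in [KS15, GL22]. Taking tuples of graph vertices as variables goes back to [RS10, RST12]. Our soundness proof adapts Gross's derivation of hypercontractivity [Gro75], using Wu's inequality for Poisson processes [Wu00]. Hypercontractivity fails on Poisson space in general; [NPY19] proves it for a restricted class of functions, different from the class used here.

## 2 Overview and Techniques

### 2.1 Where the Exponent Comes From

Suppose a fractional solution assigns the accepted string $a$ to an edge with probability $c=\mu^\tau$. Each variable in $a$ then has marginal at least $c$. Because the cardinality is prescribed and no variable is heavy, we can also afford to set *every* variable to $1$ with probability about $\mu$.

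Independent rounding therefore produces an accepted string $b$ with probability about
$$\max(c,\mu)^{|a\cap b|}\mu^{|b\setminus a|}=c\,\mu^{\Phi_{a,b}(\tau)}.$$
The adversary chooses $a$ and $\tau$, and the algorithm chooses $b$. The value of this game is $A$.

### 2.2 Where the Logarithm Comes From

If the maximum of $\Phi_a$ is isolated, some optimal $b$ shares at least two coordinates with $a$. A correlation of order $1/L$ between these coordinates is already visible to Gaussian rounding. To make the correlation this small, the adversary must give up a factor $L$. If the maximum is attained on an interval, then at an interior point every optimal $b$ shares exactly one coordinate with $a$, and correlations do not help.

To round a basic semidefinite program, we multiply the marginals by exponentials of Gaussians. Conditioning on the success of an edge then amounts to shifting the Gaussian vector. The cardinality constraint on the SDP vectors shows that such a shift barely changes the number of ones.

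### 2.3 Our Approach to Hardness: Poisson Configurations

A variable of our instance is a Poisson configuration of graph vertices. An edge is generated from a common configuration by moving each point one step and adding fresh points. In the YES case, we test whether a configuration meets the non-expanding set.

In the NO case, the fresh points bound the $L^2$ norm of the effect of adding one point. The step on a small-set expander spreads this effect out, so its third moment is negligible. Gross's argument then applies with negligible error and gives the sharp Gaussian hypercontractive inequality. This inequality replaces the dictatorship test, the influence decoding and the mixing lemma of earlier reductions.

## 3 Notation and Preliminaries

The symbols $\lesssim,\gtrsim,\asymp,O,\Omega$ hide factors depending only on $r$ and $|\Sigma|$, unless stated otherwise.

### 3.1 Small-Set Expansion Hypothesis

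A regular weighted graph is a symmetric stochastic matrix $P$ on a finite set $U$. Given $\delta$ such that $\delta|U|\ge2$ is an integer, put
$$m(T)=\frac{|T|}{\delta|U|},\qquad \mathcal E(T,T')=\int 1_T\cdot P1_{T'}\,dm .$$

**Hypothesis 3.1 (SSEH [RS10]).** For every $\gamma>0$ there is a rational $\delta>0$ such that it is NP-hard to distinguish the following cases.

- **YES.** Some $S$ with $m(S)=1$ has $\mathcal E(S,S)\ge1-\gamma$.
- **NO.** Every $S$ with $m(S)=1$ has $\mathcal E(S,S)\le\gamma$.

We call a NO instance a *$\gamma$-expander*.

### 3.2 Poisson Configurations

A *configuration* is a finite multiset $\xi$ of points of $U$. We write $\xi\sim\mathrm{Poi}(u)$ if the multiplicities $\xi(x)$ are independent Poisson variables with means $u\,m(x)$. The random configuration $P\xi$ is obtained by letting each point of $\xi$ take an independent step of $P$. If $\xi\sim\mathrm{Poi}(u)$, then $P\xi\sim\mathrm{Poi}(u)$. The sum of independent samples of $\mathrm{Poi}(u)$ and $\mathrm{Poi}(u')$ has law $\mathrm{Poi}(u+u')$.

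Let $D_x\varphi(\xi)=\varphi(\xi+\{x\})-\varphi(\xi)$. For bounded $\varphi$ and $\xi\sim\mathrm{Poi}(u)$, direct calculation with the Poisson probabilities gives
$$\mathbb E\big[\varphi\cdot(\xi(x)-u\,m(x))\big]=u\,m(x)\,\mathbb E D_x\varphi,\qquad \frac{d}{du}\mathbb E\varphi=\mathbb E\int D_x\varphi\,dm(x).\tag{1}$$

**Theorem 3.2 ([Wu00]).** Let $\varphi$ be positive, bounded, and bounded away from zero. Under $\mathrm{Poi}(u)$,
$$\mathrm{Ent}(\varphi):=\mathbb E[\varphi\ln\varphi]-\mathbb E\varphi\,\ln\mathbb E\varphi\ \le\ u\,\mathbb E\int\Psi(\varphi,D_x\varphi)\,dm(x),$$
where $\Psi(y,z)=(y+z)\ln(y+z)-y\ln y-(1+\ln y)z$.

### 3.3 Relaxations

The *basic LP* has a distribution $(x_{v,\sigma})_\sigma$ for each variable $v$. For each edge $e$ it has a distribution $\theta_e$ on $\Sigma^e$ with these marginals. It requires $\sum_vx_{v,\sigma}=\nu_\sigma n$ for all $\sigma$, and it maximizes $\mathbb E_e\Pr_{\theta_e}[\psi=1]$.

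In the Boolean case write $x_v=x_{v,1}$. The *basic SDP* adds a unit vector $u_\emptyset$ and vectors $u_v$ such that
$$\langle u_v,u_\emptyset\rangle=\|u_v\|^2=x_v,\qquad \langle u_v,u_{v'}\rangle\ge0,\qquad \sum_vu_v=\mu n\,u_\emptyset,\tag{2}$$
and $\langle u_v,u_{v'}\rangle=\Pr_{\theta_e}[X_v=X_{v'}=1]$ for $v,v'\in e$. Both programs have value at least $\mathsf{Opt}$. As usual, we ignore the arbitrarily small numerical error in solving them.

Only Theorem 1.3 uses the Lasserre hierarchy, through the following result.

**Theorem 3.3 ([RT12]).** For every $\zeta>0$, one can find in time $n^{\mathrm{poly}(r,1/\zeta)}$ a solution of the basic SDP with value at least $\mathsf{Opt}-\zeta$ and with $\mathbb E_{v,v'}|\langle u_v,u_{v'}\rangle-x_vx_{v'}|\le\zeta$.

## 4 The Reduction

Fix rational frequencies $\nu$, an accepted string $a$, and a nonempty set $I\subseteq[r]$. Fix also positive rationals $c$, $s_i$ and $t_i$ for $i\in[r]$, and a number $\rho<1$. We call these parameters *admissible* if
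$$t_i=1\ \ (i\notin I),\qquad \frac c\rho<t_i\le1\ \ (i\in I),\qquad \sum_is_i\le1,\qquad \sum_{i:a_i=\sigma}s_it_i\le\nu_\sigma\ \ (\sigma\in\Sigma).$$

**Theorem 4.1.** Assume SSEH. For all admissible parameters and every $\zeta>0$, it is NP-hard to distinguish the following cases. The instance has disjoint classes of variables $V_1,\dots,V_r$ with $|V_i|=s_in$.

- **YES.** $\mathsf{Opt}\ge1-\mathrm e^{-c}-\zeta$.
- **NO.** Take any labeling, and let $m_{i,\sigma}$ be the fraction of $V_i$ labeled $\sigma$. For every $b\in\Sigma^r$ and $J\subseteq I$,
$$\Pr_e[e\text{ is labeled }b]\le\zeta+\prod_{i\notin I}m_{i,b_i}\prod_{i\in J}m_{i,b_i}^{1/(1+\rho(|J|-1))}.\tag{3}$$

### 4.1 Test Distribution

We choose $\gamma$ sufficiently small in terms of the parameters and $\zeta$, and take $\delta$ and an instance $(U,P)$ from Hypothesis 3.1. We then choose a constant $R$ such that a sample of $\mathrm{Poi}(1)$ has more than $R$ points with probability at most $\zeta/(4r)$.

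> **Variables.** For $i\in I$, each variable of $V_i$ is a copy of a configuration with at most $R$ points. The number of copies of $\xi$ is proportional to its probability under $\mathrm{Poi}(t_i)$. For $i\notin I$, the class $V_i$ has no structure. Variables outside the classes lie in no edge.
>
> **Edges.**
> 1. Sample $\xi_0\sim\mathrm{Poi}(c)$.
> 2. Independently for each $i\in I$, let $\xi_i=P\xi_0+\eta_i$, where $\eta_i\sim\mathrm{Poi}(t_i-c)$.
> 3. Condition on the event $\mathcal G$ that every $\xi_i$ has at most $R$ points.
> 4. For $i\in I$, let $v_i\in V_i$ be a uniform copy of $\xi_i$. For $i\notin I$, let $v_i\in V_i$ be uniform. Output $(v_1,\dots,v_r)$.

*Figure 1: The reduction.*

Before conditioning, $\xi_i\sim\mathrm{Poi}(t_i)$, so $\Pr[\mathcal G]\ge1-\zeta/4$.

The probability of $\xi$ under $\mathrm{Poi}(t_i)$ is proportional to $(t_i/(\delta|U|))^{|\xi|}/\prod_x\xi(x)!$. For $|\xi|\le R$ these numbers have a common denominator of size $\mathrm{poly}(|U|)$. We can therefore choose $n=\mathrm{poly}(|U|)$ so that all copy counts, class sizes and numbers $\nu_\sigma n$ are integers. The exponential normalizations also cancel in Step 3. Hence the edge weights are rational and computable in polynomial time.

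## 5 Completeness

Let $S$ witness the YES case. For $i\in I$, give the label $a_i$ to the copies of all configurations that meet $S$. For $i\notin I$, give the label $a_i$ to all of $V_i$.

Under $\mathrm{Poi}(t_i)$ the expected number of points in $S$ is $t_i$. Conditioning on having at most $R$ points does not increase this expectation. Thus at most $s_it_in$ variables of $V_i$ have been labeled. By admissibility, the partial labeling extends to a feasible one.

Consider the points of $\xi_0$ that lie in $S$ and whose $|I|$ moved copies all lie in $S$. Their number is Poisson with mean
$$c\int_S(P1_S)^{|I|}\,dm\ \ge\ c\Big(1-r\int_S(1-P1_S)\,dm\Big)\ \ge\ c(1-r\gamma).$$
If such a point exists and $\mathcal G$ holds, the edge is labeled $a$. The value is therefore at least $1-\mathrm e^{-c}-r\gamma-\zeta/4\ge1-\mathrm e^{-c}-\zeta$.

## 6 Soundness

The analysis rests on the following inequality. We prove it in Section 7.

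**Lemma 6.1 (Hypercontractivity over a small-set expander).** For all $p>1$, $0<c<t'<t$ and $\varepsilon>0$ there is $\gamma>0$ such that the following holds on every $\gamma$-expander, whatever the value of $\delta$. Let $f$ be a $[0,1]$-valued function on configurations, and let
$$g(\xi)=\mathbb E f(P\xi+\eta),\qquad \eta\sim\mathrm{Poi}(t-c).$$
Then
$$\|g\|_{L^p(\mathrm{Poi}(c))}\le\|f\|_{L^{1+(p-1)c/t'}(\mathrm{Poi}(t))}+\varepsilon .$$

### 6.1 Proof of Theorem 4.1

The YES case was proved in Section 5. For the NO case, fix a labeling, a string $b$ and a set $J\subseteq I$.

For $i\in J$, let $f_i(\xi)$ be the fraction of the copies of $\xi$ in $V_i$ that are labeled $b_i$. Put $f_i(\xi)=0$ if $|\xi|>R$. Then $\mathbb Ef_i\le m_{i,b_i}$ under $\mathrm{Poi}(t_i)$. Let $g_i(\xi_0)=\mathbb E[f_i(\xi_i)\mid\xi_0]$. The $\xi_i$ are independent given $\xi_0$, so
$$\Pr_e[e\text{ is labeled }b]\le\frac1{\Pr[\mathcal G]}\prod_{i\notin I}m_{i,b_i}\cdot\mathbb E_{\xi_0}\prod_{i\in J}g_i(\xi_0).$$

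If $|J|\le1$, this gives (3). Otherwise apply Hölder's inequality with $p=|J|$, and then Lemma 6.1 with $t=t_i$ and $t'=c/\rho$. Writing $p'=1+\rho(p-1)$, we get
$$\mathbb E\prod_{i\in J}g_i\le\prod_{i\in J}\|g_i\|_p\le\prod_{i\in J}\big(\|f_i\|_{p'}+\varepsilon\big)\le\prod_{i\in J}\big(m_{i,b_i}^{1/p'}+\varepsilon\big).$$
Taking $\varepsilon$ small in terms of $\zeta$ and $r$ proves (3). ∎

In the applications below, $\zeta$ is chosen negligibly small. We use that every feasible labeling has $m_{i,\sigma}\le\nu_\sigma/s_i$, and that $1-\mathrm e^{-c}\ge c(1-c/2)$.

### 6.2 Hardness in Theorem 1.4

Let $(a,c_0)$ attain the minimum defining $\Lambda$. At a constant-factor cost we may assume that $c_0$ is rational. Take
$$I=[r],\qquad t_i=\max(c_0,\nu_{a_i}),\qquad s_i=\frac{\nu_{a_i}}{r\,t_i},\qquad \rho=\frac1{L_\nu},\qquad c=\frac{c_0}{2L_\nu}.$$
These parameters are admissible, and the YES value is $\Omega(c_0/L_\nu)$.

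Put $p_i(\sigma)=\min(1,\nu_\sigma t_i/\nu_{a_i})$. Then $m_{i,\sigma}\le r\,p_i(\sigma)$ and $p_i(\sigma)\ge\mathrm e^{-L_\nu}$. Consequently,
$$m_{i,\sigma}^{1/(1+\rho(r-1))}\le r\,p_i(\sigma)^{1-\rho(r-1)}\le r\,\mathrm e^{r}p_i(\sigma).$$
Sum (3), with $J=[r]$, over all accepted $b$. The NO value is
$$O\Big(\max_b\prod_ip_i(b_i)\Big)=O(c_0\Lambda).$$
The ratio of the two values is $O(\Lambda L_\nu)$. ∎

### 6.3 Hardness in Theorem 1.2

Substitute $c=\mu^\tau$ in the definition of $\Lambda$. Up to constants, the $i$th factor is $\mu^{\min(\tau,1)}$ if $i\in a\cap b$, is $\mu$ if $i\in b\setminus a$, and is $1$ if $i\notin b$. Hence
$$\Lambda\big(\psi,(1-\mu,\mu)\big)\asymp\mu^A.\tag{4}$$
So the case $B=1$ follows from Section 6.2. If $A=0$, or if $\mu$ is bounded below in terms of $r$, there is nothing to prove once $C_2$ is large.

Suppose that $A>0$, $B=0$ and $\mu$ is small. Choose $a$ and an interior point $\tau\in(0,1)$ of an interval on which $\Phi_a=A$.

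If $\Phi_{a,b}(\tau)=A$, then the linear function $\Phi_{a,b}$ has a local minimum at $\tau$. Its slope $|a\cap b|-1$ is therefore zero. It follows that there is a constant $\Delta\in(0,1)$ such that $\Phi_{a,b}(\tau)\ge A+\Delta$ whenever $|a\cap b|\ge2$.

Take $I=a$, a rational $\rho\in(0,\Delta/r^2]$, and a rational $c\in[\mu^\tau,2\mu^\tau]$. For $i\in a$ let $t_i=2c/\rho$ and $s_i=\mu/(rt_i)$. For $i\notin a$ let $s_i=1/(2r)$. These parameters are admissible for small $\mu$, and the YES value is $\Omega(\mu^\tau)$.

In the NO case, $m_{i,1}\lesssim\mu^\tau$ for $i\in a$, and $m_{i,1}\lesssim\mu$ for $i\notin a$. Apply (3) with $J=a\cap b$, where $b$ is accepted.

- If $|J|\le1$, the bound is $O(\mu^{\tau+\Phi_{a,b}(\tau)})=O(\mu^{\tau+A})$.
- If $|J|\ge2$, the bound is $O(\mu^{\tau+\Phi_{a,b}(\tau)-\rho r^2})=O(\mu^{\tau+A})$.

The ratio is thus $O(\mu^A)$. There are finitely many predicates of arity $r$, so the constant depends only on $r$. ∎

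### 6.4 Hardness in Theorem 1.3

Take $a=I=[r]$, $s_i=1/r$ and $t_i=\mu$. Let $\rho=1/(r(r-1)L)$, and choose a rational $c<\rho\mu$ with $c=(1-o(1))\rho\mu$. The YES value is $(1-o(1))\rho\mu$.

In the NO case the numbers $m_{i,1}$ have average $\mu$, so their product is at most $\mu^r$. By (3), the value is at most
$$\zeta+\mu^{r/(1+\rho(r-1))}\le\zeta+\mu^{r-\rho r(r-1)}=\zeta+\mathrm e\,\mu^r.$$
The ratio is $(1+o(1))\,\mathrm e\,r(r-1)\mu^{r-1}L$. ∎

## 7 Proof of Lemma 6.1

### 7.1 Step 1: An Expander Step Flattens Bounded Functions

**Claim 7.1.** For all $K\ge1$ and $\kappa>0$ there is $\gamma>0$ such that, on every $\gamma$-expander,
$$|v|\le1\ \text{ and }\ \int v^2\,dm\le K\quad\Longrightarrow\quad\int|Pv|^3\,dm\le\kappa .$$

*Proof.* Let $M\ge1$ and let $m(T),m(T')\le M$. Split each set into at most $4M$ parts of size at most $\lfloor\delta|U|/2\rfloor$. Any two parts lie in a common set of measure $1$. Hence $\mathcal E(T,T')\le16M^2\gamma$.

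Fix $\theta\in(0,1)$, and take $T=\{|v|>\theta\}$ and $T'=\{|Pv|>2\theta\}$. Since $P$ contracts $L^2(m)$, both sets have measure at most $M=K/\theta^2$. On $T'$ we have $P1_T\ge|Pv|-\theta>\theta$. Therefore $\theta\,m(T')\le16M^2\gamma$, and
$$\int|Pv|^3\,dm\le2\theta K+m(T')\le2\theta K+16K^2\gamma/\theta^5.$$
Choose first $\theta$ and then $\gamma$ small. ∎

### 7.2 Step 2: The Interpolation Has Small Increments

We may assume $\varepsilon<1$. For $u\in[c,t']$ define
$$G_u(\xi)=\frac\varepsilon2+\mathbb Ef(P\xi+\eta),\qquad\eta\sim\mathrm{Poi}(t-u).$$
Then $G_u$ takes values in $[\varepsilon/2,2]$, and $G_c=g+\varepsilon/2$.

Because $P$ preserves the Poisson laws, $G_u(\xi)=\mathbb E\,G_{u+h}(\xi+\eta')$ for $\eta'\sim\mathrm{Poi}(h)$. Differentiating at $h=0$ gives
$$\partial_uG_u=-\int D_xG_u\,dm(x).\tag{5}$$

**Claim 7.2.** For every $\kappa>0$, if $\gamma$ is small enough in terms of $\kappa$ and $t-t'$, then $\int|D_xG_u(\xi)|^3\,dm(x)\le\kappa$ for all $\xi$ and all $u\in[c,t']$.

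*Proof.* Fix $\xi$ and $u$. Let $\varphi(\eta)=\mathbb E f(P\xi+\eta)$, where the expectation is over the steps taken by $\xi$. Let $v(y)=\mathbb E D_y\varphi(\eta)$ for $\eta\sim\mathrm{Poi}(t-u)$. Then $|v|\le1$. A point added at $x$ also takes a step of $P$, so $D_xG_u(\xi)=(Pv)(x)$.

The standardized multiplicities of $\eta$ are orthonormal. Bessel's inequality and (1) give
$$(t-u)\int v^2\,dm\le\mathrm{Var}(\varphi)\le1 .$$
Now apply Claim 7.1 with $K=\max(1,1/(t-t'))$. ∎

### 7.3 Step 3: Differentiating the Norm

Let $q=q(u)=1+(p-1)c/u$. Then $q(c)=p$ and $q'=-(q-1)/u$. In this step expectations are under $\mathrm{Poi}(u)$, and we abbreviate $G=G_u$. Hidden constants may depend on $p,c,t,\varepsilon$, but not on the graph or on $\delta$. Put
$$\mathcal D=\mathbb E\int G^{q-2}(D_xG)^2\,dm(x).$$

We use two Taylor expansions on the interval $[\varepsilon/2,2]$. Both have remainder $O(|D_xG|^3)$, whose integral is $O(\kappa)$ by Claim 7.2.

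First, hold the exponent $q$ fixed. By (1) and (5),
$$\partial_u\,\mathbb EG^q=\mathbb E\int\big[(G+D_xG)^q-G^q-qG^{q-1}D_xG\big]\,dm=\frac{q(q-1)}2\,\mathcal D+O(\kappa).$$

Second, $\Psi(G^q,D_xG^q)=\tfrac{q^2}2G^{q-2}(D_xG)^2+O(|D_xG|^3)$. Theorem 3.2 therefore gives
$$\mathrm{Ent}(G^q)\le\frac{uq^2}2\,\mathcal D+O(\kappa).$$

Since $q'<0$ and $\mathbb EG^q\ge(\varepsilon/2)^p$, these estimates yield
$$\begin{aligned}\frac d{du}\ln\|G_u\|_{q(u)}&=\frac1{\mathbb EG^q}\Big[\frac{q'}{q^2}\,\mathrm{Ent}(G^q)+\frac1q\,\partial_u\mathbb EG^q\Big]\\&\ge\frac1{\mathbb EG^q}\Big[-\frac{q-1}2\mathcal D+\frac{q-1}2\mathcal D-O(\kappa)\Big]\ \ge\ -O(\kappa).\end{aligned}$$

### 7.4 Finishing the Proof

Integrating from $c$ to $t'$ gives $\|G_c\|_p\le\mathrm e^{O(\kappa)}\|G_{t'}\|_{q(t')}$.

If $\xi\sim\mathrm{Poi}(t')$ and $\eta\sim\mathrm{Poi}(t-t')$, then $P\xi+\eta\sim\mathrm{Poi}(t)$. Jensen's inequality thus gives $\|G_{t'}\|_{q(t')}\le\|f\|_{q(t')}+\varepsilon/2$. Taking $\kappa$ small proves the lemma. ∎

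## 8 The Rounding Algorithms

In Sections 8.1 and 8.2, each variable either *proposes* a label or abstains. If no label $\sigma$ is proposed more than $\nu_\sigma n$ times, we accept all proposals and extend them to a feasible labeling. Otherwise we output an arbitrary feasible labeling.

Since $\nu_\sigma n\ge2r$, the proposals on an edge are accepted whenever the variables outside it propose each $\sigma$ at most $\nu_\sigma n/2$ times.

We analyze one edge $e$ at a time and index its variables by $[r]$. Let $a$ be the most likely accepted string under $\theta_e$, and let $c$ be its probability. The edge has objective value at most $|\Sigma|^rc$, so we may assume $c>0$. It suffices to compare the probability of satisfying $e$ with $c$.

### 8.1 The Algorithm in Theorem 1.4

Solve the basic LP and let $y_v=\sum_\sigma x_{v,\sigma}/\nu_\sigma$. Then $y_v\ge1$ and $\sum_vy_v=|\Sigma|n$. Put $\beta=1/(4|\Sigma|)$. Independently, each variable $v$ picks a uniform label $\sigma$ and proposes it with probability $\beta\min(1,\nu_\sigma y_v)$.

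The expected number of proposals of $\sigma$ is at most $\beta\nu_\sigma n$. By Markov's inequality and a union bound, the variables outside $e$ stay within half of every quota with probability at least $1/2$. This event is independent of the proposals on $e$.

We also have $y_i\ge\max(1,c/\nu_{a_i})$. So for every $b$, the edge is labeled $b$ with probability
$$\gtrsim\ \prod_i\min\big\{1,\ \nu_{b_i}\max(1,c/\nu_{a_i})\big\}.$$
For the best accepted $b$, this product is at least $c\,\Lambda$. ∎

By (4), this also proves Theorem 1.2(1) when $B=0$, and when $\mu$ is bounded below in terms of $r$.

### 8.2 The Algorithm in Theorem 1.2

Assume that $B=1$ and that $\mu$ is small. Set
$$\eta=\frac A{2r},\qquad\lambda^2=\frac{\eta L}{2r},\qquad\beta=\frac1{2r+10}.$$

> 1. Solve the basic SDP and put $t_v=\max(x_v,\mu)$.
> 2. Let $w_v=u_v/\sqrt{t_v}$ if $t_v\le\mu^\eta$, and let $w_v=0$ otherwise.
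> 3. Sample a standard Gaussian vector $g$, and put $Q_v=\beta t_v\exp\big(\lambda\langle g,w_v\rangle-\lambda^2\|w_v\|^2/2\big)$.
> 4. Independently, each $v$ proposes $1$ with probability $\frac12\min(1,Q_v)$, proposes $0$ with probability $\beta/2$, and otherwise abstains.

*Figure 2: Rounding by Gaussian tilting.*

Note that $\|w_v\|\le1$, that all inner products $\langle w_v,w_{v'}\rangle$ are nonnegative, and that $\sum_vt_v\le2\mu n$. The theorem follows from the next two lemmas.

**Lemma 8.1.** For every $b\subseteq[r]$, the edge is labeled $b$ with probability $\Omega(Z_b)$, where
$$Z_b=\prod_{i\in b}t_i\cdot\exp\Big(\lambda^2\sum_{\{i,j\}\subseteq b}\langle w_i,w_j\rangle\Big)$$
and the sum runs over pairs of distinct elements.

**Lemma 8.2.** Some accepted $b$ has $Z_b\gtrsim c\,\mu^AL$.

*Proof of Lemma 8.1.* Let $W=\sum_{i\in b}w_i$. Then
$$\prod_{i\in b}Q_i=\beta^{|b|}Z_b\cdot\exp\big(\lambda\langle g,W\rangle-\lambda^2\|W\|^2/2\big).$$
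The last factor is the density of the Gaussian with mean $\lambda W$ with respect to the standard one. Write $\Pr^*$ and $\mathbb E^*$ for this shifted law.

Let $\mathcal H$ be the event that $Q_i\le1$ for all $i\in b$ and that the variables outside $e$ stay within half of both quotas. Proposals are independent given $g$. Hence the edge is labeled $b$ with probability at least $(\beta/2)^rZ_b\Pr^*[\mathcal H]$. It remains to show that $\Pr^*[\mathcal H]\ge1/2$.

We have $\mathbb E^*Q_v=\beta t_v\exp(\lambda^2\langle w_v,W\rangle)$, where $0\le\langle w_v,W\rangle\le r$ and $\mathrm e^{\lambda^2r}=\mu^{-\eta/2}$. Either $w_v=0$ or $t_v\le\mu^\eta$, and in both cases $\mathbb E^*Q_v\le\beta$. So the condition $Q_i\le1$ fails for some $i\in b$ with probability at most $r\beta$.

Next, if $w_i\ne0$, then (2) gives
$$\sum_vt_v\langle w_v,w_i\rangle\le\frac1{\sqrt{t_i}}\sum_v\langle u_v,u_i\rangle=\frac{\mu n\,x_i}{\sqrt{t_i}}\le\mu n\cdot\mu^{\eta/2}.$$
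By convexity, $\mathrm e^{\lambda^2y}\le1+(y/r)\mu^{-\eta/2}$ for $y\in[0,r]$. Therefore
$$\sum_v\mathbb E^*Q_v\le\beta(2\mu n+\mu n)=3\beta\mu n.$$
By Markov's inequality, more than $\mu n/2$ variables outside $e$ propose $1$ with probability at most $3\beta$. Similarly, more than $(1-\mu)n/2$ of them propose $0$ with probability at most $2\beta$. The total failure probability is at most $(r+5)\beta=1/2$. ∎

*Proof of Lemma 8.2.* Write $c=\mu^{\tau'}$. Let $X=\max_bZ_b/(c\mu^A)$, where $b$ ranges over accepted strings. We have $t_i\ge\max(c,\mu)$ for $i\in a$, and $t_i\ge\mu$ for all $i$. Hence $Z_b\ge c\,\mu^{\Phi_{a,b}(\tau')}$, and
$$X\ge\mu^{\Phi_a(\tau')-A}.\tag{6}$$

We may assume $X\le L$. For small $\mu$, (6) then forces $\max_\tau\Phi_a(\tau)=A$. Since $B=1$, this maximum is attained at a single point $\tau\in(0,1]$. Moreover $\tau\ge A/(r-1)$, because $A\le\Phi_{a,a}(\tau)\le(r-1)\tau$.

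The slopes of $\Phi_a$ are at least $1$ to the left of $\tau$ and at most $-1$ to its right. This has two consequences.

- We have $\Phi_a(\tau')\le A-|\tau'-\tau|$. By (6), $\ 1/X\le c/\mu^\tau\le X$.
- Some accepted $b$ with $\Phi_{a,b}(\tau)=A$ has left slope at least $1$ at $\tau$. That is, $k:=|a\cap b|\ge2$.

Fix this $b$, so that $A=\tau(k-1)+|b\setminus a|$. For $i\in a\cap b$ put $z_i=t_i/c\ge1$, and let $z$ be the geometric mean of these $k$ numbers. Then
$$\frac1c\prod_{i\in b}t_i\ \ge\ \mu^{|b\setminus a|}c^{k-1}z^k\ \ge\ \mu^AX^{-(k-1)}z^k.\tag{7}$$

The left side is at most $X\mu^A$, so $z\le X\le L$. Thus every $i\in a\cap b$ has $t_i\le L^{k+1}\mu^\tau\le\mu^\eta$, and so $w_i=u_i/\sqrt{t_i}$. For distinct $i,j\in a\cap b$ we have $\langle u_i,u_j\rangle\ge c$, and hence $\langle w_i,w_j\rangle\ge(z_iz_j)^{-1/2}$. By the AM–GM inequality, these inner products sum to at least $1/z$.

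Combining this with (7) and the bound $\mathrm e^y\ge y^k/k!$, we obtain
$$X\ \ge\ X^{-(k-1)}z^k\,\mathrm e^{\lambda^2/z}\ \ge\ X^{-(k-1)}\lambda^{2k}/k!\,.$$
Hence $X\ge\lambda^2/k\gtrsim L$. ∎

### 8.3 The Algorithm in Theorem 1.3

Let $\mu$ be small. Instances with $n<\mu^{-(2r+4)}$ have constant size and are solved exactly. For larger $n$, a uniformly random set of size $\mu n$ shows that $\mathsf{Opt}\ge\mu^r/2$. Apply Theorem 3.3 with $\zeta=\mu^{2r+6}$, and let $\varepsilon=L^{-1/2}$.

Define jointly Gaussian standard variables $N_v$ as follows. If $x_v<\mu^2$, then $N_v$ is independent of all the others. Otherwise, $N_v$ is the inner product of a common Gaussian vector with $(u_v-x_vu_\emptyset)/\sqrt{x_v}$, plus independent noise of variance $x_v$. Distinct variables of the second kind have correlation
$$\frac{\langle u_v,u_{v'}\rangle-x_vx_{v'}}{\sqrt{x_vx_{v'}}}.$$

> 1. With probability $\varepsilon$, form $S$ by including each $v$ independently with probability $(x_v+\mu)/4$.
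> 2. Otherwise let $S=\{v:N_v\ge h_v\}$, where $h_v$ is chosen so that $\Pr[N_v\ge h_v]=p_v:=(1-\varepsilon)\mu^{1-1/r}x_v^{1/r}$.
> 3. If $|S|\le\mu n$, extend $S$ to a set of size $\mu n$. Otherwise output any set of that size.

*Figure 3: Rounding for AND.*

**The size of $S$.** In both branches $\mathbb E|S|\le(1-\varepsilon)\mu n$; in the second this is Jensen's inequality. The covariance of two Gaussian threshold events is at most the absolute correlation of the underlying variables. So in each branch $\mathrm{Var}(|S|/n)\le\zeta/\mu^2+1/n$. By Chebyshev's inequality,
$$\Pr[|S|>\mu n]\le2L\mu^{2r+2}=o(\mu^{r-1}\mathsf{Opt}).$$
It therefore suffices to prove, for each edge, that
$$\Pr[e\subseteq S]\ge(1-o(1))\,\mathrm e\,r(r-1)\,\mu^{r-1}L\cdot c.\tag{8}$$
Here $c\le\min_ix_i$ is the probability of the all-ones string under $\theta_e$.

**Case (i): $c\le\mu/L^2$, or some $x_i\ge\mu L^2$.** Then $\prod_i(x_i+\mu)\ge c\mu^{r-1}L^2$. The first branch alone contributes at least $4^{-r}L^{3/2}\mu^{r-1}c$, which gives (8).

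**Case (ii): $\mu/L^2<c\le x_i<\mu L^2$ for all $i$.** Now $h_i^2=(2+o(1))L$. The correlation of $N_i$ and $N_j$ is at least
$$\frac c{\sqrt{x_ix_j}}-\mu L^2\ \ge\ \frac{(1-\varepsilon)c}{\sqrt{x_ix_j}}.$$
Let $H$ be the symmetric matrix with zero diagonal and off-diagonal entries
$$H_{ij}=\min\Big\{\frac{(1-\varepsilon)c}{\sqrt{x_ix_j}},\ L^{-3/4}\Big\}.$$
By Slepian's inequality, replacing the covariance matrix of $(N_i)_{i\in[r]}$ by $\mathrm{Id}+H$ can only decrease the probability that $N_i\ge h_i$ for all $i$.

We have $(\mathrm{Id}+H)^{-1}=\mathrm{Id}-H+O(L^{-3/2})$ and $\det(\mathrm{Id}+H)=1+o(1)$. So on the box $\prod_i[h_i,h_i+1]$, the density with covariance $\mathrm{Id}+H$ is at least $(1-o(1))\exp(\sum_{i<j}H_{ij}h_ih_j)$ times the standard density. The box has standard Gaussian measure $(1-o(1))\prod_ip_i$.

Let $\bar x=(\prod_ix_i)^{1/r}$, so that $\bar x\ge c$. We conclude that
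$$\Pr[e\subseteq S]\ge(1-o(1))\,\mu^{r-1}\,\bar x\,\exp\Big((2-o(1))L\sum_{i<j}H_{ij}\Big).$$

If some $H_{ij}=L^{-3/4}$, the exponential is at least $\exp(L^{1/4})$, and (8) follows. Otherwise the AM–GM inequality gives
$$\sum_{i<j}H_{ij}\ge(1-\varepsilon)\binom r2\frac c{\bar x}.$$
Applying $\mathrm e^y\ge\mathrm e\,y$ then gives (8). ∎

## Appendix A: Examples

Throughout, $0\le\tau\le1$.

**Constant ratio.** If $a$ contains an accepted $b$ with $|b|\le1$, then $\Phi_a\le0$. If it contains no such $b$, then $\Phi_a(\tau)>0$ for small positive $\tau$. So $A=0$ exactly when every accepted string contains an accepted string of weight at most $1$. This is the same criterion that [GL22] found in its model.

**Two disjoint strings.** Let their weights be $1\le w\le s$, with $s\ge2$. The heavier string has $\Phi_a(\tau)=\min\{(s-1)\tau,\ w-\tau\}$. This is maximized only at $\tau=w/s$, with value $w-w/s$. If $w<s$, the lighter string has $\Phi_a\le w-1<w-w/s$. Thus $A=w-w/s$ and $B=1$. The example of [GL23] is the case $w=1$, $s=2$.

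**A curve without a logarithm.** Let the accepted strings be $1110$ and $1001$. Then $\Phi_{1110}(\tau)=\min\{2\tau,1\}$ and $\Phi_{1001}(\tau)=\tau$. The maximum $A=1$ is attained on $[1/2,1]$, so $B=0$.

**Symmetric predicates.** Let the least accepted weight be $w\ge2$. Every accepted $a$ contains an accepted string of weight $w$, so $\Phi_a(\tau)\le(w-1)\tau$. Also $\Phi_a(1)=w-1$. Thus $A=w-1$ is attained only at $\tau=1$, and $B=1$.
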